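\documentclass[twoside,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mydef}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{eg}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem*{thm*}{Theorem}

\title{A local-global principle for thin orbits via polynomial walks}
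\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use polynomial walks to prove a local-global principle for thin groups that contain a transvection. In particular, let $\Gamma\leq\SL_2(\bZ)$ be a non-elementary group with a parabolic element and growth exponent $\delta$, and let $f$ be a non-zero integral linear form in the matrix entries. Then all but $O(N^{1-(2\delta-1)/16+\epsilon})$ of the integers up to $N$ that pass the congruence conditions belong to $f(\Gamma)$. Since $\delta>1/2$ for every such group, this is always a power saving; the earlier theorem of this kind required $\delta>0.99$. The method also applies to semigroups, and to Zariski dense subgroups of $\SL_d$ and $\Sp_d$, among them the thin symplectic hypergeometric groups. Previous work relied on spectral gaps and the circle method. Our proof uses Linnik's theorem and the large sieve instead.
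\end{abstract}

\maketitle
\raggedbottom

\section{Introduction}

\subsection{Background.}
Zaremba conjectured that every positive integer is the denominator of a continued fraction whose partial quotients are bounded by an absolute constant. Bourgain and Kontorovich \cite{BKZ} proved this for a set of integers of density one. They also proved a density one theorem for the curvatures in an integral Apollonian packing \cite{BKA}. Both results address the following problem. Given a group or semigroup $\Gamma\subset\GL_d(\bZ)$ and an integral linear form
\[
f(X)=\sum_{i,j}f_{ij}X_{ij},\qquad f_{ij}\in\bZ,
\]
which integers belong to $f(\Gamma)$? The difficult case is that of a \emph{thin} $\Gamma$, which for a group means infinite index in the integer points of its Zariski closure.

An integer $n$ is \emph{admissible} if $n\in f(\Gamma)+m\bZ$ for every $m\geq1$. We write
\[
E(N)=\#\{1\leq n\leq N \mid n\text{ is admissible and }n\notin f(\Gamma)\}.
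\]
The local-global conjecture for thin orbits (see the survey \cite{Kon}) predicts that $E(N)$ is bounded as soon as $\Gamma$ is large enough for a typical integer to have many representations. Reciprocity laws can make this prediction fail along sparse sequences such as the squares \cite{HKRS,RS}. The form of the conjecture that survives these examples is the \emph{density one local-global principle}:
\begin{equation}\label{eq:LG}
E(N)=O(N^{1-\eta})\qquad\text{for some }\eta>0.
\end{equation}

\subsection{Earlier work on thin orbits.}
Let $\|\cdot\|$ be the Euclidean operator norm. For $\Gamma\subset\GL_2(\bZ)$ put
\[
\Gamma_X=\{\gamma\in\Gamma\mid\|\gamma\|\leq X\},\qquad
\delta=\delta(\Gamma)=\liminf_{X\to\infty}\frac{\log|\Gamma_X|}{2\log X}\leq1.
\]
For a finitely generated non-elementary Fuchsian group, this is the usual critical exponent. There are about $N^{2\delta}$ matrices of norm at most $N$, so the expected range of validity of \eqref{eq:LG} is $\delta>1/2$. The known range is much smaller.

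\begin{thm}[Bourgain--Kontorovich \cite{BK}, Zhang \cite{Zh}]\label{thm:old}
There is an explicit constant $0.99<\delta_0<1$ with the following property. Let $\Gamma\leq\SL_2(\bZ)$ be a finitely generated thin group with $\delta>\delta_0$, and let $f(\gamma)=\langle v\gamma,w\rangle$ with $v,w\in\bZ^2$ primitive. Then \eqref{eq:LG} holds if $\Gamma$ is free and has no parabolic elements \cite{BK}, and also if $\Gamma$ has parabolic elements \cite{Zh}.
\end{thm}

The proofs combine the circle method with a spectral gap for the congruence subgroups of $\Gamma$. Related methods give \eqref{eq:LG} for a class of circle packings \cite{FSZ}, and a density one theorem for periodic billiard trajectories in the regular pentagon \cite{KZ}. For continued fractions with a finite alphabet, the required value of $\delta$ has been lowered to about $0.78$, see \cite{Kan}. The recent preprints \cite{Shk,Zh2} on Zaremba's conjecture concern alphabets for which $\delta$ is close to $1$.

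By a theorem of Beardon \cite{Be}, a non-elementary group with a parabolic element has $\delta>1/2$. For these groups, the conjecture thus leads to a question with no hypothesis on the size of $\Gamma$.

\begin{question}\label{q}
Does \eqref{eq:LG} hold for every non-elementary $\Gamma\leq\SL_2(\bZ)$ that contains a parabolic element?
\end{question}

To our knowledge, \cite{Zh} is the best previous result on this question.

\subsection{An approach without spectral gaps}
We answer Question~\ref{q} affirmatively, for all linear forms and with an explicit exponent.

\begin{thm}\label{thm:SL2}
Let $\Gamma\leq\SL_2(\bZ)$ be a subgroup such that
\begin{enumerate}
\item $\Gamma$ is non-elementary;
\item $\Gamma$ contains a parabolic element.
\end{enumerate}
Let $f$ be a non-zero integral linear form. Then the admissible integers are a union of residue classes to a single modulus, $\delta>1/2$, and for every $\epsilon>0$
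\[
E(N)\ll_{\Gamma,f,\epsilon}N^{1-\frac{2\delta-1}{16}+\epsilon}.
\]
\end{thm}

\begin{remark}
For groups, replacing $f$ by $-f$ gives the same bound for negative integers. We do not prove that $E(N)$ is bounded, and we say nothing about groups without parabolic elements. The implied constants are ineffective, because Siegel's theorem is used.
\end{remark}

\begin{eg}
For $q\geq3$, the group generated by $\left(\begin{smallmatrix}1&q\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\q&1\end{smallmatrix}\right)$ is thin, and its critical exponent tends to $1/2$ as $q\to\infty$. Theorem~\ref{thm:SL2} applies for all $q$. We may take $f$ to be a matrix entry, or the trace. The second choice describes, up to a power-saving error, the set of lengths of closed geodesics on the quotient surface.
\end{eg}

The idea of the proof comes from Bulinski and Fish \cite{BF}. They observed that products of powers of unipotent elements, which they call \emph{polynomial walks}, trace out polynomial families inside an orbit. A classical theorem about polynomials can then do the work of a deep theorem about the group. In their study of recurrence, Weyl's equidistribution theorem replaces the results of Benoist and Quint.

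Here we use the walk $(s,t)\mapsto g_0u^s\gamma u^tg_1$, where $u$ is unipotent. Along it, $f$ is a polynomial
\[
(A+Bs)+(C+Ds)t.
\]
For each $s$, its values fill an arithmetic progression. By Linnik's theorem we can choose $s$ so that the common difference is a prime, up to a bounded factor. As $\gamma$ varies we obtain many residue classes modulo many primes, and the large sieve shows that few integers avoid them all.

\subsection{A generalization to semigroups}
The argument needs neither inverses nor an actual unipotent element of $\Gamma$.

\begin{mydef}
A \emph{linear walk} in a semigroup $\Gamma\subset\GL_2(\bZ)$ is a sequence of the form $g+tR$, $t=0,1,2,\ldots$, with $R\neq0$, all of whose terms lie in $\Gamma$.
\end{mydef}

\begin{thm}\label{thm:semi}
Let $\Gamma\subset\GL_2(\bZ)$ be a semigroup that acts irreducibly on $\bR^2$ and contains a linear walk. Let $f$ be a non-zero integral linear form. Assume that $\Gamma$ is a group or that $f\geq0$ on $\Gamma$. Then all the conclusions of Theorem~\ref{thm:SL2} hold.
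\end{thm}

\begin{corol}\label{cor:CF}
Let $\cA$ be a set of positive integers that contains an infinite arithmetic progression. Let $\mathcal D$ be the set of denominators of the finite continued fractions with all partial quotients in $\cA$. Then there are $M\geq1$ and $\eta>0$ such that all but $O(N^{1-\eta})$ of the positive integers $n\leq N$ in $\mathcal D+M\bZ$ belong to $\mathcal D$.
\end{corol}

In the generality of Theorem~\ref{thm:semi}, a power saving is the most that can be expected.

\begin{eg}[Rickards--Stange \cite{RS}]
Let $\Gamma$ be the semigroup generated by the maps $(x,y)\mapsto(x+y,y)$ and $(x,y)\mapsto(x,y+4x)$, and let $f(\gamma)$ be the first coordinate of $\gamma(2,3)$. The values $2+t(3+8k)$ show that every integer is admissible. Both maps preserve the Jacobi symbol $\left(\frac xy\right)$, and $\left(\frac23\right)=-1$. Hence no square is represented, and $E(N)\geq\lfloor\sqrt N\rfloor$. Theorem~\ref{thm:semi} gives $E(N)=O(N^{1-\eta})$.
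\end{eg}

\subsection{Groups of higher rank}
A \emph{transvection} is a unipotent matrix $u$ for which $u-I$ has rank one.

\begin{thm}\label{thm:rank}
Let $d\geq2$, and let $G$ be either $\SL_d$ or the symplectic group of a non-degenerate alternating form on $\bQ^d$. Let $\Gamma\leq\SL_d(\bZ)$ be a Zariski dense subgroup of $G$ that contains a transvection. Then there is $\eta=\eta(\Gamma)>0$ such that, for every non-zero integral linear form $f$, the admissible integers are a union of residue classes to a single modulus and $E(N)\ll_{\Gamma,f}N^{1-\eta}$.
\end{thm}

\begin{eg}[Hypergeometric groups]
Let $\Gamma\leq\SL_4(\bZ)$ be generated by the companion matrices $a$ and $b$ of $(x-1)^4$ and $x^4+x^3+x^2+x+1$. This is the monodromy group of the mirror quintic family. It is Zariski dense in $\Sp_4$ \cite{BH} and thin \cite{BT}, and $a^{-1}b$ is a transvection. So \eqref{eq:LG} holds for the trace and for every non-zero integral linear form on any non-zero orbit in $\bZ^4$. The same is true of every integral hypergeometric group with symplectic Zariski closure.
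\end{eg}

\subsection{Sieve formulation}
The large sieve reduces Theorem~\ref{thm:semi} to the following statement.

\begin{thm}\label{thm:sieve}
Let $\Gamma$ and $f$ be as in Theorem~\ref{thm:semi}. There is $M\geq1$ such that the following holds for every admissible $n_0$, every $\epsilon>0$ and all sufficiently large $Y$. There are sets $\cR_p\subset\bZ/p\bZ$, indexed by the primes $p\leq Y$, such that
\begin{enumerate}
\item $\sum_{p\leq Y}|\cR_p|/p\geq Y^{(2\delta-1)/8-\epsilon}$;
\item if $n\geq Y^{5/4}$, $n\equiv n_0\pmod M$ and $n\bmod p\in\cR_p$ for some $p$, then $n\in f(\Gamma)$.
\end{enumerate}
\end{thm}

\medskip
\textit{Sources of the method.} Besides \cite{BF}, we draw on the following. Polynomial families inside a thin orbit were used for Apollonian packings by Sarnak \cite{Sar} and by Bourgain and Fuchs \cite{BFu}. The progressions produced by a parabolic element are the starting point of \cite{Zh}. Applying the large sieve to a family of parametric solutions goes back to Vaughan's work on the Erd\H{o}s--Straus equation \cite{Vau}. Lemma~\ref{lem:growth} is Beardon's argument, adapted to semigroups.

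\section{Constructing many polynomial walks}

In Sections 2--4, $\Gamma$ and $f$ are as in Theorem~\ref{thm:semi}. The reduction of $\Gamma$ modulo any $m$ is a subsemigroup of a finite group, and is therefore a group. We use this fact repeatedly, beginning with a normalization.

\begin{lemma}\label{lem:normal}
In proving Theorems~\ref{thm:semi} and~\ref{thm:sieve}, we may assume that
\begin{equation}\label{eq:normal}
\Gamma u\subset\Gamma,\qquad\text{where }u=\begin{pmatrix}1&q\\0&1\end{pmatrix}\text{ and }q\geq1.
\end{equation}
\end{lemma}

\begin{proof}
Let $g+tR$ be a linear walk. The polynomial $\det(I+tg^{-1}R)$ takes only the values $\pm1$ at non-negative integers, so it is constant. Thus $g^{-1}R$ is nilpotent, and $g+tR=gu^t$ with $u=I+g^{-1}R$. After conjugating in $\GL_2(\bZ)$ and changing $f$ accordingly, $u$ has the stated form. Put
\[
\Gamma'=\{h\in\Gamma\mid hu^t\in\Gamma\text{ for all }t\geq0\}.
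\]
This is a semigroup that contains $g$ and $\Gamma g$, and $\Gamma'u\subset\Gamma'$. Since $\Gamma g\subset\Gamma'\subset\Gamma$, it has the same exponent $\delta$ as $\Gamma$ and the same reduction modulo every $m$. A line preserved by $g$ and by $\Gamma g$ is preserved by $\Gamma$, so $\Gamma'$ is irreducible. If $\Gamma$ is a group, then $u\in\Gamma$ and $\Gamma'=\Gamma$. We may therefore replace $\Gamma$ by $\Gamma'$.
\end{proof}

We assume \eqref{eq:normal} until the end of Section 4. Long polynomial walks show that $\Gamma$ is large, because the harmonic series diverges.

\begin{lemma}\label{lem:growth}
We have $\delta>1/2$.
\end{lemma}

\begin{proof}
By irreducibility there is $h\in\Gamma$ with $h_{21}\neq0$. Choose an integer $K$ that is at least $|h_{11}/h_{21}|+1$ and at least $|h_{22}/h_{21}|$. Put $\mathcal I=[-K,K]$ and $a_j=hu^{5Kj}\in\Gamma$ for $j\geq1$. We let matrices act by M\"obius transformations. The intervals $u^{5Kj}\mathcal I$ are pairwise disjoint. If $y$ lies in one of them, then $y+h_{22}/h_{21}\geq1$, and so
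\[
h(y)=\frac{h_{11}}{h_{21}}-\frac{\det h}{h_{21}^2\,(y+h_{22}/h_{21})}\in\mathcal I.
\]
Hence the sets $a_j\mathcal I$ are pairwise disjoint subsets of $\mathcal I$.

Fix $\kappa\geq2$ with $\|a_j\|\leq\kappa j$ for all $j$. Choose $J$ with $\sum_{j\leq J}(\kappa j)^{-1}>1$, and then $\sigma>1$ with $\sum_{j\leq J}(\kappa j)^{-\sigma}=1$. Give the word $(j_1,\ldots,j_k)$ in the alphabet $\{1,\ldots,J\}$ the weight $\prod_i\kappa j_i$. For $X>\kappa J$, let $\mathcal W$ be the set of words whose weight exceeds $X/(\kappa J)$, but none of whose proper prefixes has this property.

Words in $\mathcal W$ have weight at most $X$, so the corresponding products $a_{j_1}\cdots a_{j_k}$ lie in $\Gamma_X$. No word in $\mathcal W$ is a prefix of another. These products therefore map $\mathcal I$ to disjoint sets, and they are distinct.

Every infinite word has exactly one prefix in $\mathcal W$. Choosing letters independently with probabilities $(\kappa j)^{-\sigma}$, we get $\sum_{w\in\mathcal W}\operatorname{weight}(w)^{-\sigma}=1$. Thus $|\Gamma_X|\geq|\mathcal W|\geq(X/\kappa J)^\sigma$, and $2\delta\geq\sigma>1$.
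\end{proof}

From now on we write $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. The pair $(c,\,a\bmod c)$ is constant along the walk $u^s\gamma u^t$. The next proposition supplies many walks that are distinguished by this pair.

\begin{prop}\label{prop:mass}
Let $M\geq3$, $\gamma_0\in\Gamma$ and $\epsilon>0$. For all sufficiently large $X$ there is a set $\Omega\subset\Gamma_X$ such that
\begin{enumerate}
\item every $\gamma\in\Omega$ satisfies $\gamma\equiv\gamma_0\pmod M$ and $c\neq0$;
\item the pairs $(c,\,a\bmod c)$, for $\gamma\in\Omega$, are distinct;
\item $\sum_{\gamma\in\Omega}1/|c|\geq X^{2\delta-1-\epsilon}$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $\epsilon<2\delta-1$. Each residue class of $\Gamma$ modulo $M$ is carried into the class of $\gamma_0$ by right multiplication by some fixed element of $\Gamma$. By the pigeonhole principle, the set $S=\{\gamma\in\Gamma_X\mid\gamma\equiv\gamma_0\pmod M\}$ has at least $X^{2\delta-\epsilon/2}$ elements when $X$ is large. They all have the same determinant, since $M\geq3$. Only $O(X)$ of them have $c=0$.

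Fix $c\neq0$ and the class of $a$ modulo $c$. The determinant fixes the class of $d$ modulo $c$, and $a$ and $d$ determine $b$. Also $|ad|\leq|c|X+1\leq2|c|X$. There are at most three values of $a$ with $|a|\leq|c|$, and each allows at most $3X/|c|$ values of $d$. For $1\leq j\leq X/|c|$ there are at most two values of $a$ with $j|c|<|a|\leq(j+1)|c|$. For these we have $|d|\leq2X/j$, which allows at most $5X/(j|c|)$ values of $d$. So each pair $(c,\,a\bmod c)$ arises from $O(X\log X/|c|)$ elements of $S$.

Let $\Omega$ contain one element of $S$ for each pair that occurs. Then
\[
X^{2\delta-\epsilon/2}\ll X+X\log X\sum_{\gamma\in\Omega}\frac1{|c|},
\]
which gives (3) for large $X$.
\end{proof}

\section{Congruence conditions along polynomial walks}

In this section we compute $f$ along a walk and deal with the small primes. We write $v_\ell$ for the $\ell$-adic valuation.

Write $f(X)=\tr(XH)$. By irreducibility, the $\Gamma$-orbit of any non-zero vector spans $\bR^2$. So we can choose $g_0\in\Gamma$ such that the first column of $Hg_0$ is non-zero, and then $g_1\in\Gamma$ with $(g_1Hg_0)_{21}\neq0$. We fix these elements and put
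\[
F(X)=f(g_0Xg_1)=f_1X_{11}+f_2X_{12}+f_3X_{21}+f_4X_{22},\qquad f_2\neq0.
\]
The sets $F(\Gamma)$ and $f(\Gamma)$ agree modulo every $m$. By \eqref{eq:normal}, $f(\Gamma)$ contains
\begin{equation}\label{eq:P}
P_\gamma(s,t):=F(u^s\gamma u^t)=A+Bs+Ct+Dst
\end{equation}
for all $\gamma\in\Gamma$ and $s,t\geq0$. If $\Gamma$ is a group, this holds for all $s,t\in\bZ$. The coefficients are the following linear functions of $\gamma$:
\begin{equation}\label{eq:ABCD}
A=F(\gamma),\qquad B=q(f_1c+f_2d),\qquad C=q(f_2a+f_4c),\qquad D=q^2f_2c.
\end{equation}
For $c\neq0$ put $\rho(\gamma)=A-BC/D\in\bQ$, and let $\Delta=f_1f_4-f_2f_3$. Expanding both sides, one checks that
\begin{align}
(C+Ds)(B+Dt)&=D\bigl(P_\gamma(s,t)-\rho(\gamma)\bigr),\label{eq:factor}\\
\rho(\gamma)&=-\frac{f_2^2\det\gamma+\Delta c^2}{f_2c}.\label{eq:rho}
\end{align}
Since $\gcd(a,c)=1$, the number $\gcd(f_2a+f_4c,c)$ divides $f_2$. Therefore
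\begin{equation}\label{eq:gcd}
\gcd(C,D)\text{ divides }M_0:=3q^2f_2^2\qquad\text{for every }\gamma\in\Gamma.
\end{equation}

\begin{prop}\label{prop:adm}
An integer is admissible if and only if it lies in $F(\Gamma)+M_0\bZ$.
\end{prop}

\begin{proof}
The condition is clearly necessary. Conversely, suppose $n\equiv F(\gamma)\pmod{M_0}$. By \eqref{eq:gcd} and Lemma~\ref{lem:multi}, the congruence $P_\gamma(s,t)\equiv n\pmod m$ is solvable for every $m$, and we may take $s,t\geq0$.
\end{proof}

We will need the difference $C+Ds$ to have bounded valuation at the primes dividing $M_0$. By \eqref{eq:factor}, this can only fail when the value represented is $\ell$-adically close to $\rho(\gamma)$. We avoid that by keeping several walks in reserve.

\begin{prop}\label{prop:local}
There is a power $M$ of $M_0$ such that, for every admissible $n$, some $\gamma_0\in\Gamma$ satisfies
\[
F(\gamma_0)\equiv n\pmod M\qquad\text{and}\qquad v_\ell(C(\gamma_0))<v_\ell(M)\quad\text{for all primes }\ell\mid M.
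\]
\end{prop}

\begin{proof}
Let $r$ be the number of primes dividing $M_0$. By Lemma~\ref{lem:growth} and Proposition~\ref{prop:mass}, the entry $c$ takes infinitely many values on each residue class of $\Gamma$ modulo $M_0$. By \eqref{eq:rho}, so does $\rho$. For each class of $F(\Gamma)$ modulo $M_0$ we can therefore fix $\gamma_1,\ldots,\gamma_{r+1}\in\Gamma$, all with $c\neq0$ and with $F(\gamma_i)$ in that class, such that the numbers $\rho_i=\rho(\gamma_i)$ are distinct. Choose $J\geq0$ so that, for all these finitely many choices,
\[
v_\ell(\rho_i-\rho_j)\leq J\quad(i\neq j)\qquad\text{and}\qquad v_\ell(D(\gamma_i))\leq J\qquad\text{for all }\ell\mid M_0.
\]
Put $M=M_0^{2J+1}$.

Let $n$ be admissible, and take the matrices attached to its class. For each $\ell\mid M_0$, at most one index $i$ has $v_\ell(n-\rho_i)>J$. So there is an $i$ with $v_\ell(n-\rho_i)\leq J$ for all $\ell\mid M_0$. By \eqref{eq:gcd} and Lemma~\ref{lem:multi}, there are $s,t$ with $P_{\gamma_i}(s,t)\equiv n\pmod M$. Then $v_\ell(P_{\gamma_i}(s,t)-\rho_i)\leq J$, and \eqref{eq:factor} gives
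\[
v_\ell\bigl(C(\gamma_i)+D(\gamma_i)s\bigr)\leq2J<v_\ell(M).
\]
By \eqref{eq:ABCD} we have $C(u^s\gamma_iu^t)=C(\gamma_i)+D(\gamma_i)s$. The reduction of $\Gamma$ modulo $M$ is a group that contains $u$. So there is $\gamma_0\in\Gamma$ with $\gamma_0\equiv u^s\gamma_iu^t\pmod M$, and it has both required properties.
\end{proof}

\section{Proof of the main sieve result}

We use two results from analytic number theory. The first is a quantitative form of Linnik's theorem, combined with Siegel's theorem. The exponent $8$ is due to Maynard \cite{May}, who treats all large moduli. The finitely many remaining moduli are covered by the prime number theorem for progressions.

\begin{thm}[Linnik, Siegel, Maynard]\label{thm:Linnik}
For every $\epsilon>0$ there are $c_\epsilon,Y_\epsilon>0$ with the following property. If $\gcd(r,m)=1$ and $Y\geq\max(m^8,Y_\epsilon)$, then
\[
\#\{p\leq Y\text{ prime}\mid p\equiv r\ (\mathrm{mod}\ m)\}\geq c_\epsilon\frac{Y}{m^{1+\epsilon}\log Y}.
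\]
\end{thm}

The second is a weak form of Montgomery's large sieve inequality \cite{Mon}; see also \cite[Chapter 7]{IK}.

\begin{thm}[Large sieve]\label{thm:LS}
Let $\cR_p\subset\bZ/p\bZ$ for the primes $p\leq Y$, and suppose these sets are not all empty. The number of integers $1\leq n\leq N$ with $n\bmod p\notin\cR_p$ for all $p\leq Y$ is
\[
\ll(N+Y^2)\Big(\sum_{p\leq Y}\frac{|\cR_p|}{p}\Big)^{-1}.
\]
\end{thm}

We now prove Theorem~\ref{thm:sieve}, in the following form.

\begin{thm*}
Let $M$ be as in Proposition~\ref{prop:local}, let $n_0$ be admissible, and let $\epsilon>0$. For all sufficiently large $Y$ there are sets $\cR_p\subset\bZ/p\bZ$, $p\leq Y$, such that
\begin{enumerate}
\item $\sum_{p\leq Y}|\cR_p|/p\geq Y^{(2\delta-1)/8-\epsilon}$;
\item if $n\geq Y^{5/4}$, $n\equiv n_0\pmod M$ and $n\bmod p\in\cR_p$ for some $p$, then $n\in f(\Gamma)$.
\end{enumerate}
\end{thm*}

\begin{proof}
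We may assume $\epsilon<1/10$. Apply Proposition~\ref{prop:local} to $n_0$ to obtain $\gamma_0$, and put $M_1=\gcd(C(\gamma_0),M)$. Let $T=Y^{1/8}$ and $X=T/K$, where the constant $K$ is so large that
\[
|A|,\ |B|,\ |C|,\ M|D|,\ 2|c|,\ M\ \leq\ T\qquad\text{for all }\gamma\in\Gamma_X.
\]
Let $\Omega\subset\Gamma_X$ be given by Proposition~\ref{prop:mass}.

For $\gamma\in\Omega$ put $m_\gamma=|D|M/M_1$. Then $m_\gamma\leq T$ and $m_\gamma\ll|c|$. Since $C\equiv C(\gamma_0)\pmod M$, the number $C/M_1$ is an integer coprime to $M$. By \eqref{eq:gcd}, it is also coprime to $m_\gamma$. For a prime $T<p\leq Y$ define
\[
\Omega_p=\{\gamma\in\Omega\mid p\equiv\sgn(D)\,C/M_1\ (\mathrm{mod}\ m_\gamma)\},\qquad
\cR_p=\{\rho(\gamma)\bmod p\mid\gamma\in\Omega_p\}.
\]
The reduction of $\rho(\gamma)$ is defined because $0<|D|<p$. For $p\leq T$ let $\cR_p=\emptyset$.

\smallskip
\textbf{Proof of (2).} Let $\gamma\in\Omega_p$. The equation
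\[
C+Ds=\sgn(D)M_1p
\]
defines an integer $s$. It is divisible by $M$, by the definition of $\Omega_p$, and it is positive because $p>|C|$. By \eqref{eq:P}, the set $f(\Gamma)$ contains
\[
A+Bs+t\sgn(D)M_1p\qquad\text{for all }t\geq0.
\]
If $\Gamma$ is a group, $t$ may be any integer. If $f\geq0$ on $\Gamma$, this progression forces $D>0$. Moreover $|A+Bs|\leq T+T(MY+T)\leq Y^{5/4}$ for large $Y$. In either case, $f(\Gamma)$ contains every $n\geq Y^{5/4}$ with $n\equiv A+Bs\pmod{M_1p}$.

Now $A+Bs\equiv A\equiv n_0\pmod M$, while \eqref{eq:factor} with $t=0$ gives $A+Bs\equiv\rho(\gamma)\pmod p$. Since $M_1\mid M$ and $p\nmid M$, statement (2) follows.

\smallskip
\textbf{Proof of (1).} We first claim that $|\cR_p|\geq|\Omega_p|/2$. Suppose that $\gamma\in\Omega_p$ and $\rho(\gamma)\equiv r\pmod p$. By \eqref{eq:rho},
\[
\Delta c^2+f_2rc+f_2^2\det\gamma\equiv0\pmod p.
\]
Here $\det\gamma=\det\gamma_0$, and the constant term is non-zero modulo $p$. Since $|c|<p/2$, there are at most two possibilities for $c$. Once $c$ is known, so is $D$, and then $C\equiv\sgn(D)M_1p\pmod D$ is known as well. By \eqref{eq:ABCD}, this determines $qf_2a$ modulo $q^2f_2c$, and hence $a$ modulo $c$. By Proposition~\ref{prop:mass}(2), it determines $\gamma$. This proves the claim.

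Next, $Y=T^8\geq m_\gamma^8$. By Theorem~\ref{thm:Linnik}, each $\gamma\in\Omega$ belongs to $\Omega_p$ for at least
\[
c_\epsilon\frac{Y}{m_\gamma^{1+\epsilon}\log Y}-T\gg\frac{YX^{-2\epsilon}}{|c|}
\]
primes $T<p\leq Y$. Using Proposition~\ref{prop:mass}(3), we conclude that
\[
\sum_{p\leq Y}\frac{|\cR_p|}{p}\geq\frac1{2Y}\sum_{T<p\leq Y}|\Omega_p|
\gg X^{-2\epsilon}\sum_{\gamma\in\Omega}\frac1{|c|}\geq X^{2\delta-1-3\epsilon}.
\]
Since $X=Y^{1/8}/K$, this implies (1) for large $Y$.
\end{proof}

\textit{Proof of Theorem~\ref{thm:semi}.}
The admissible integers are described by Proposition~\ref{prop:adm}, and $\delta>1/2$ by Lemma~\ref{lem:growth}. Apply Theorem~\ref{thm:sieve} with $Y=N^{1/2}$ to each admissible class modulo $M$. An integer in that class which is not in $f(\Gamma)$ is either smaller than $N^{5/8}$ or avoids all the sets $\cR_p$. By Theorem~\ref{thm:LS},
\[
E(N)\ll N^{5/8}+N^{1-\frac{2\delta-1}{16}+\epsilon}.
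\]
The second term dominates, because $\delta\leq1$. \qed

\section{Proofs of Theorems \ref{thm:SL2} and \ref{thm:rank} and of Corollary \ref{cor:CF}}

\textit{Proof of Theorem~\ref{thm:SL2}.}
A non-elementary group acts irreducibly on $\bR^2$. The square $u$ of a parabolic element is a non-trivial unipotent matrix, so $u^t=I+t(u-I)$ is a linear walk. Now apply Theorem~\ref{thm:semi}. \qed

\medskip
\textit{Proof of Corollary~\ref{cor:CF}.}
Let $\Gamma$ be the semigroup generated by the matrices $\left(\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right)$ with $a\in\cA$. Then $\mathcal D=f(\Gamma)$, where $f$ is the upper left entry, and $f\geq0$ on $\Gamma$. Two distinct generators have no common eigenvector, and the progression in $\cA$ gives a linear walk. So Theorem~\ref{thm:semi} applies. \qed

\medskip
For the rest of this section, $\Gamma$ and $G$ are as in Theorem~\ref{thm:rank}. We will cover the admissible integers by finitely many translates of a subgroup generated by two transvections. The translates are found with a hyperplane-fleeing walk in the sense of \cite{BF}. The \emph{content} of an integer vector is the greatest common divisor of its entries.

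Write the given transvection as $u_1=I+R_1$. Here $R_1=w_1\xi_1$, where $w_1$ is an integer column vector, $\xi_1$ is an integer row vector, and $\xi_1w_1=0$. The group $G$ is connected and acts irreducibly, so $g\mapsto(\xi_1gw_1)(\xi_1g^{-1}w_1)$ is a non-zero function on $G$. It is therefore non-zero somewhere on $\Gamma$. This gives a conjugate $u_2=I+R_2\in\Gamma$ of $u_1$, with $R_2=w_2\xi_2$, such that
\[
\lambda:=\xi_1w_2\neq0\qquad\text{and}\qquad\mu:=\xi_2w_1\neq0.
\]
In particular, $w_1,w_2$ are linearly independent, and so are $\xi_1,\xi_2$. Put $\Lambda=\langle u_1,u_2\rangle$.

\begin{lemma}\label{lem:slice}
There is $\eta>0$, depending only on $\lambda$ and $\mu$, with the following property. Let $\phi$ be an integral linear form on $\Mat_d$, and suppose that
\[
e=\gcd\bigl(\phi(R_1),\phi(R_2),\phi(R_1R_2),\phi(R_2R_1)\bigr)\neq0.
\]
Then every $n\equiv\phi(I)\pmod e$ is admissible for $(\Lambda,\phi)$, and all but $O(N^{1-\eta})$ of these integers in $[1,N]$ lie in $\phi(\Lambda)$.
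\end{lemma}

\begin{proof}
The polynomial $\phi(u_1^su_2^tu_1^r)$ has degree at most one in each variable. The four numbers defining $e$ are among its non-constant coefficients. Lemma~\ref{lem:multi} gives the first assertion.

We have $\bQ^d=W\oplus W'$, where $W$ is spanned by $w_1,w_2$ and $W'=\ker\xi_1\cap\ker\xi_2$. The group $\Lambda$ acts trivially on $W'$. In the basis $w_1,w_2$, it acts on $W$ as the non-elementary group
\[
\Lambda_0=\left\langle\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\begin{pmatrix}1&0\\\mu&1\end{pmatrix}\right\rangle\leq\SL_2(\bZ).
\]
Hence there are integers $k\geq1$ and $k_0$, and an integral linear form $\psi$ on $\Mat_2$, such that $k\phi(X)-k_0=\psi(X|_W)$ for all $X\in\Lambda$. The form $\psi$ is non-zero, because $\phi$ is not constant on $\Lambda$. If $n$ is admissible for $(\Lambda,\phi)$, then $kn-k_0$ is admissible for $(\Lambda_0,\psi)$. The second assertion now follows from Theorem~\ref{thm:SL2}.
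\end{proof}

The next lemma is a version of the construction in \cite[Section 2]{BF}, with algebraic varieties in place of affine subspaces.

\begin{lemma}\label{lem:walk}
There are $\Gamma$-conjugates $s_1,\ldots,s_r$ of $u_1$ such that the polynomial walk
\[
g(t)=s_1^{t_1}\cdots s_r^{t_r},\qquad t\in\bZ^r,
\]
has Zariski dense image in $G$.
\end{lemma}

\begin{proof}
For any list of conjugates, the Zariski closure $Z$ of the image is irreducible and contains $I$. Choose the list so that $\dim Z$ is maximal. Appending a further conjugate $s$ produces an irreducible closed set containing $Z$, which must equal $Z$. So $Zs^t\subset Z$ for all $t\in\bZ$, and $Z$ contains the group generated by the conjugates of $u_1$. The closure of that group is infinite and is normalized by $\Gamma$, hence by $G$. Since $G$ is almost simple, the closure is $G$.
\end{proof}

The entries of $g(t)$ and $g(t)^{-1}$ are polynomials in $t$ with integer coefficients. By the Chinese remainder theorem, congruence conditions on $g(t)$ that can be met at each of finitely many primes can be met simultaneously. Also, for a non-zero row vector $\xi$ and a non-zero column vector $y$, the polynomials $\xi g(t)y$ and $\xi g(t)^{-1}y$ are non-zero.

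\begin{lemma}\label{lem:coprime}
There is $e_1\geq1$ such that the following holds for every positive multiple $m$ of $e_1$.
\begin{enumerate}
\item Let $y\neq0$ be an integer column vector such that every prime dividing its content divides $m$. Then there is $\tau\in\Gamma$ with $\tau\equiv I\pmod m$ such that every prime dividing both $\xi_1\tau y$ and $\xi_2\tau y$ divides $m$.
\item The same holds for an integer row vector $\zeta\neq0$ and the numbers $\zeta\tau w_1$ and $\zeta\tau w_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (2) is statement (1) for the transposed group, so we prove (1). Put
\[
z(t)=g(t)R_1g(t)^{-1}y=\bigl(\xi_1g(t)^{-1}y\bigr)\,g(t)w_1.
\]
For every rational $y\neq0$, the polynomial $\xi_2z(t)$ is a product of two non-zero polynomials. Thus the row vectors $\xi_2g(t)R_1g(t)^{-1}$ span $\bQ^d$. Choose $e_1$ so that their integer span contains $e_1\bZ^d$. Then, for $y$ as in (1) and every prime $\ell\nmid m$, some value of $\xi_2z(t)$ is not divisible by $\ell$.

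We use the elements $\tau=g(t)u_1^{ms}g(t)^{-1}\in\Gamma$. They are congruent to $I$ modulo $m$ and satisfy $\tau y=y+ms\,z(t)$. Put $a=\xi_1y$ and $b=\xi_2y$. After replacing $y$ by its image under one such element, which does not change the content, we may assume $(a,b)\neq(0,0)$. Then
\[
Q(t)=a\,\xi_2z(t)-b\,\xi_1z(t)=\bigl(\xi_1g(t)^{-1}y\bigr)\cdot(a\xi_2-b\xi_1)g(t)w_1
\]
is a non-zero polynomial. Choose $t$ so that $\ell\nmid\xi_2z(t)$ for every prime $\ell\nmid m$ dividing $\gcd(a,b)$, and so that $Q(t)\neq0$. This is possible because a non-zero polynomial cannot vanish on a coset of a finite index subgroup of $\bZ^r$.

A common prime divisor of $\xi_1\tau y=a+ms\,\xi_1z(t)$ and $\xi_2\tau y=b+ms\,\xi_2z(t)$ divides $Q(t)$. For each of the finitely many primes $\ell\nmid m$ dividing $Q(t)$, we require $s\equiv1\pmod\ell$ if $\ell\mid\gcd(a,b)$, and $s\equiv0\pmod\ell$ otherwise. With such an $s$, none of these primes is a common divisor.
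\end{proof}

\textit{Proof of Theorem~\ref{thm:rank}.}
Write $f(X)=\tr(XH)$. Fix a non-zero row $\zeta$ of $H$, and let $h$ be its content. The matrix $R_1R_2=\lambda w_1\xi_2$ has rank one and trace $\lambda\mu\neq0$. By Lemmas~\ref{lem:walk} and~\ref{lem:span}, the matrices $g(t)^{-1}R_1R_2g(t)$ span $\Mat_d(\bQ)$. Choose $e_0\geq1$ so that their integer span contains $e_0\Mat_d(\bZ)$, and put
\[
m=(\lambda\mu e_0e_1h)^2.
\]

\textbf{Claim:} For every $\gamma_0\in\Gamma$ there are $h_0,h_1\in\Gamma$ such that the form $\phi(X)=f(h_0Xh_1)$ satisfies $\phi(I)\equiv f(\gamma_0)\pmod m$, and the number $e$ of Lemma~\ref{lem:slice} divides $m$.

The integer span of the values $f(\gamma_0g(t)^{-1}R_1R_2g(t))$ contains $f(e_0\Mat_d(\bZ))$, and hence contains $e_0h$. By the Chinese remainder theorem, there is $g=g(t)$ with
\begin{equation}\label{eq:val}
v_\ell\bigl(f(\gamma_0g^{-1}R_1R_2g)\bigr)\leq v_\ell(e_0h)<v_\ell(m)\qquad\text{for all primes }\ell\mid m.
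\end{equation}

Apply Lemma~\ref{lem:coprime}(2) to $\zeta\gamma_0g^{-1}$, which has content $h$. We obtain $\tau_0\equiv I\pmod m$ such that, with $h_0=\gamma_0g^{-1}\tau_0$, all prime divisors of $\gcd(\zeta h_0w_1,\zeta h_0w_2)$ divide $m$. This greatest common divisor equals $\zeta h_0w$ for some $w\in\bZ w_1+\bZ w_2$. It is thus a coordinate of $Hh_0w$. So the vector $y=gHh_0w$ is non-zero, and all prime divisors of its content divide $m$. Apply Lemma~\ref{lem:coprime}(1) to $y$ to obtain $\tau_1\equiv I\pmod m$, and put $h_1=\tau_1g$.

With $L=h_1Hh_0$ we have $\phi(X)=\tr(XL)$, and therefore
\[
\phi(R_1)=\xi_1Lw_1,\quad\phi(R_2)=\xi_2Lw_2,\quad\phi(R_1R_2)=\lambda\,\xi_2Lw_1,\quad\phi(R_2R_1)=\mu\,\xi_1Lw_2.
\]
A prime $\ell\nmid m$ dividing these four numbers would divide both $\xi_1Lw=\xi_1\tau_1y$ and $\xi_2Lw=\xi_2\tau_1y$, which is impossible. For $\ell\mid m$, inequality \eqref{eq:val} and the congruences $\tau_0\equiv\tau_1\equiv I\pmod m$ give $v_\ell(\phi(R_1R_2))<v_\ell(m)$. Hence $e\mid m$. Finally, $h_0h_1\equiv\gamma_0\pmod m$, and the claim is proved.

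Apply the claim to one $\gamma_0$ for each residue class of $f(\Gamma)$ modulo $m$. Since $\phi(\Lambda)\subset f(\Gamma)$, Lemma~\ref{lem:slice} shows that every integer in $f(\Gamma)+m\bZ$ is admissible, and that all but $O(N^{1-\eta})$ of those in $[1,N]$ belong to $f(\Gamma)$. \qed

\appendix

\section{Two algebraic lemmas}

\begin{lemma}\label{lem:multi}
Let $P\in\bZ[t_1,\ldots,t_r]$ be non-constant and of degree at most one in each variable. Let $e$ be the greatest common divisor of its non-constant coefficients. If $n\equiv P(0)\pmod e$, then $P(t)\equiv n\pmod m$ is solvable for every $m\geq1$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, it suffices to show that $Q=(P-P(0))/e$ takes every value modulo every prime power $\ell^k$. The polynomial $Q$ is non-constant modulo $\ell$. So for some $i$ we can write $Q=Q_0+t_iQ_1$, where $Q_0$ and $Q_1$ do not involve $t_i$ and $Q_1$ is non-zero modulo $\ell$. A polynomial of degree at most one in each variable is determined by its values on $\{0,1\}^{r-1}$. Hence $Q_1$ is a unit modulo $\ell$ at one of these points. Fix the other variables at that point and let $t_i$ vary.
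\end{proof}

\begin{lemma}\label{lem:span}
Let $G$ be as in Theorem~\ref{thm:rank}, and let $R\in\Mat_d(\bQ)$ have rank one and non-zero trace. Then the conjugates of $R$ by the elements of any Zariski dense subset of $G(\bQ)$ span $\Mat_d(\bQ)$.
\end{lemma}

\begin{proof}
A linear form that vanishes on these conjugates vanishes on all $G(\bQ)$-conjugates of $R$. Let $\kappa=\tr R$. The group $G(\bQ)$ acts transitively on the pairs $(w,\xi)$ with $\xi w=\kappa$. This is elementary for $\SL_d$, and it is Witt's theorem for the symplectic group. After rescaling, we see that the form vanishes on $w\xi$ whenever $\xi w\neq0$. Such pairs are Zariski dense among all pairs, so the form vanishes on every matrix of rank one. It is therefore zero.
\end{proof}

\end{document}
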